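\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\small

\title{\bf The sharp reverse Urysohn inequality in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize We prove that every convex body in $\R^3$ has an affine image of the same volume whose mean width is at most that of a regular tetrahedron of this volume. For symmetric bodies the tetrahedron can be replaced by the regular octahedron. In both cases the extremal bodies are unique up to affine maps. Equivalently, we find the best upper bound for the average perimeter of the planar projections of a body in minimal mean width position. Together with Ball's reverse isoperimetric inequality, this solves the reverse isoperimetric problem for all the quermassintegrals in $\R^3$.
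\end{abstract}

\section{Introduction}

Giannopoulos, Koldobsky and Valettas \cite{GKV} estimated the average surface area
\begin{equation}\label{eq:average}
\int_{S^{n-1}}S(P_{\xi^{\perp}}(K))\,d\sigma(\xi)
\end{equation}
of the hyperplane projections of a convex body $K$ in $\R^n$, when $K$ is in one of the classical positions. By Kubota's formula, \eqref{eq:average} is a constant multiple of the quermassintegral $V_{n-2}(K)$. Among bodies of volume $1$ it is smallest for the ball, and it is unbounded from above unless the position is restricted. This leads to the question of how large \eqref{eq:average} can be in the best position of $K$, and for which bodies.

More generally, the reverse isoperimetric problem for the quermassintegral $V_k$, of degree $k$, asks for the bodies of volume $1$ that maximize $\min\{V_k(A(K)):A\in SL(n)\}$. The planar case is due to Behrend \cite{Behrend} and Gustin \cite{Gustin}. For $k=n-1$, Ball \cite{Ball} proved that the maximum is attained by the simplex, and by the cube in the symmetric class; the equality cases were settled by Barthe \cite{Barthe-BL}. The case $k=1$ is the reverse Urysohn problem (see \cite{GMR}). Paouris and Pathak \cite{PP} recently showed that the simplex and the cross-polytope are extremal for every $k$ up to an absolute constant in $V_k^{1/k}$; for $k=1$ this was obtained independently by Bizeul (see \cite[\S 1.3.2]{PP}). As is noted in \cite[\S 1.3.3]{PP}, the exact answer has been known only for $k=n-1$.

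We settle the first remaining case, $n=3$ and $k=1$. Let $w(K)$ be the spherical average of the support function of $K$, and define the minimal mean width parameter
\begin{equation}
w_K:=\min\Big\{w(A(K))/|A(K)|^{\frac13}:A\in GL(3)\Big\}.
\end{equation}

\begin{theorem}\label{th:general}
For every convex body $K$ in $\R^3$,
\begin{equation}
w_K\ls \frac{3^{4/3}}{2^{3/2}\pi}\arccos\Big(-\frac13\Big)=0.9303\ldots,
\end{equation}
with equality if and only if $K$ is a tetrahedron.
\end{theorem}

In the symmetric class, the extremal body is different from the one in Ball's theorem.

\begin{theorem}\label{th:symmetric}
For every symmetric convex body $K$ in $\R^3$,
\begin{equation}
w_K\ls \frac{3^{4/3}}{2^{7/6}\pi}\arccos\frac13=0.7551\ldots,
\end{equation}
with equality if and only if $K$ is a linear image of the regular octahedron.
\end{theorem}

The cube has $w_K=3/4$, within one percent of the maximum. In $\R^3$ the average \eqref{eq:average} equals $2\pi w(K)$. Thus, a body of volume $1$ in minimal mean width position satisfies
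\begin{equation}
\int_{S^2}S(P_{\xi^{\perp}}(K))\,d\sigma(\xi)\ls 5.8455\ldots,
\end{equation}
the bound becomes $4.7449\ldots$ if $K$ is symmetric, and both constants are best possible.

The closest earlier sharp results concern fixed positions. The simplex has the largest mean width among bodies whose John ellipsoid is the unit ball (Barthe \cite{Barthe-width}), and the smallest among bodies whose L\"owner ellipsoid is the unit ball (Schmuckenschl\"ager \cite{Schm}). In each case the simplex is extremal for the volume in the same direction, so these theorems do not give the sharp bound for the ratio $w(K)/|K|^{1/3}$.

Our proof uses two positions. In L\"owner's position we apply the following reverse form of Minkowski's inequality $S(K)\ls 4\pi w(K)^2$.

\begin{theorem}\label{th:bonnesen}
If a convex body $K$ in $\R^3$ is contained in a ball of radius $R$, then
\begin{equation}\label{eq:bonnesen}
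S(K)\gr 4\pi\,w(K)\,\big(2w(K)-R\big).
\end{equation}
\end{theorem}

This is proved in Section 3. It is nearly an equality for the tetrahedron and the octahedron, and it settles the problem for all bodies except those whose volume is close to the least possible in L\"owner's position. In Section 4 we show that such a body is almost filled by an inscribed tetrahedron or octahedron. General stability theorems in this direction can be found in \cite{BH-stability} and \cite{BFH}. We need explicit constants that are valid for a deficit of a few percent, and we obtain them directly. In Section 5 we pass to the position in which the inscribed polytope is regular, and prove the sharp inequality there. All numerical estimates in the paper are evaluations of explicit elementary expressions.

The argument is three-dimensional. For $n\gr4$ and $k\ls n-2$ we do not determine the extremal bodies; some questions are stated at the end.

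\section{Notation and background}

We write $\|\cdot\|_2$ for the Euclidean norm of $\R^3$, $B_2^3$ for its unit ball and $\sigma$ for the rotationally invariant probability measure on $S^2$. The volume and the surface area of $K$ are $|K|$ and $S(K)$. Symmetric means $K=-K$. The facts from the Brunn--Minkowski theory that we use can be found in \cite{Schneider}.

\medskip

\noindent{\bf 2.1. Support functions and mixed volumes.} Let $h_K$ be the support function of a convex body $K$. We normalize the three quermassintegrals so that they equal $1$ for $B_2^3$:
\begin{equation}
w(K)=\int_{S^2}h_K\,d\sigma,\qquad s(K)=\frac{S(K)}{4\pi},\qquad v(K)=\frac{3|K|}{4\pi}.
\end{equation}
If $\sigma_L$ is the surface area measure of $L$, then
\begin{equation}\label{eq:mixed}
V(K,L,L)=\frac13\int_{S^2}h_K\,d\sigma_L.
\end{equation}
By the monotonicity of mixed volumes, $V(K,L,L)\ls|K|$ whenever $L\subseteq K$. Also,
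\begin{equation}\label{eq:vs}
s(K)\ls v(K)\quad\hbox{if } B_2^3\subseteq K,
\end{equation}
with equality for polytopes all of whose facets touch $B_2^3$.

Let $\nabla_S$ and $\Delta_S$ be the spherical gradient and Laplacian. For almost every $u\in S^2$ there is a unique point $x_K(u)\in K$ with $\langle x_K(u),u\rangle=h_K(u)$, and
\begin{equation}\label{eq:gradient}
\|x_K(u)\|_2^2=h_K(u)^2+\|\nabla_Sh_K(u)\|_2^2.
\end{equation}
If $h_K$ is smooth, then $\rho_K=h_K+\frac12\Delta_Sh_K$ is the mean of the principal radii of curvature. It is non-negative, and
\begin{equation}\label{eq:rho}
w(K)=\int_{S^2}\rho_K\,d\sigma,\qquad s(K)=\int_{S^2}h_K\rho_K\,d\sigma.
\end{equation}
Integrating by parts and using \eqref{eq:gradient} we get
\begin{equation}\label{eq:surface}
s(K)=\frac32\int_{S^2}h_K^2\,d\sigma-\frac12\int_{S^2}\|x_K(u)\|_2^2\,d\sigma(u).
\end{equation}
This formula extends to all convex bodies by dominated convergence, because $K_j\to K$ implies $x_{K_j}\to x_K$ almost everywhere.

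\medskip

\noindent{\bf 2.2. The two extremal polytopes.} Let $\Delta$ and $O$ be a regular tetrahedron and a regular octahedron circumscribed about $B_2^3$. Their edge lengths are $2\sqrt6$ and $\sqrt6$. We treat the two theorems in parallel: $P=\Delta$ in the {\it general case}, and $P=O$ in the {\it symmetric case}, where $K$ is assumed symmetric. From Proposition \ref{prop:window} on, $R$ is the circumradius of $P$ and $N$ is its number of vertices. For a polytope, $8\pi w$ is the sum of the edge lengths multiplied by the exterior dihedral angles. This gives the following values.
\begin{equation*}
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c|c|c}
P&N&R&w(P)&v(P)=s(P)&\gamma:=w(P)^3/v(P)\\ \hline
\Delta&4&3&\frac{3\sqrt6}{2\pi}\arccos(-\frac13)=2.23457\ldots&\frac{6\sqrt3}{\pi}=3.30797\ldots&3.37303\ldots\\
O&6&\sqrt3&\frac{3\sqrt6}{2\pi}\arccos\frac13=1.43966\ldots&\frac{3\sqrt3}{\pi}=1.65398\ldots&1.80405\ldots
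\end{array}
\end{equation*}
The constants in Theorems \ref{th:general} and \ref{th:symmetric} are the values of $w(P)/|P|^{1/3}$.

Both polytopes are in minimal mean width position. This follows from the criterion of \cite{GM}, or directly as follows. The matrix $\int x_P(u)\otimes u\,d\sigma(u)$ commutes with the irreducible symmetry group of $P$, so it equals $\frac13w(P)I$. If $A$ is positive definite and $\det A=1$, then
\begin{equation*}
w(A(P))\gr\int_{S^2}\langle x_P(u),Au\rangle\,d\sigma(u)=\frac{{\rm tr}A}{3}\,w(P)\gr w(P).
\end{equation*}
By the polar decomposition,
\begin{equation}\label{eq:wP}
w_P=w(P)/|P|^{\frac13}.
\end{equation}

\medskip

\noindent{\bf 2.3. L\"owner's position.} We say that $K$ is in {\it normalized L\"owner position} if the ellipsoid of minimal volume containing $K$ is the circumscribed ball $RB_2^3$ of $P$. John's theorem (see \cite{Ball}) then provides a finitely supported probability measure $\mu$ on $K\cap RS^2$, even in the symmetric case, such that
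\begin{equation}\label{eq:john}
\int x\,d\mu(x)=0,\qquad \int x\otimes x\,d\mu(x)=\frac{R^2}{3}I.
\end{equation}
It also gives, in both cases,
\begin{equation}\label{eq:john-ball}
B_2^3\subseteq\conv({\rm supp}\,\mu)\subseteq K\subseteq RB_2^3.
\end{equation}
The uniform measure on the vertices of $P$ satisfies \eqref{eq:john} as well.

\medskip

\noindent{\bf 2.4. Random tetrahedra.} Wagner and Welzl \cite{WW} proved that the convex hull of $d+1$ independent points, with a common absolutely continuous distribution in $\R^d$, contains any given point with probability at most $2^{-d}$. Integrating over $K$, we see that independent points $X_1,\ldots,X_4$ with a common distribution on a convex body $K$ in $\R^3$ satisfy
\begin{equation}\label{eq:WW}
{\mathbb E}\,|\conv\{X_1,\ldots,X_4\}|\ls\frac{|K|}{8}.
\end{equation}
Absolute continuity is not needed in \eqref{eq:WW}, since the left-hand side is continuous under weak convergence of probability measures on $K$.

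\section{Surface area and mean width in L\"owner's position}

\noindent{\bf Proof of Theorem \ref{th:bonnesen}.} By translation and approximation we may assume that $h=h_K$ is smooth and that $K$ lies in the interior of $RB_2^3$. Then $R+h>0$, and $\|\nabla_Sh\|_2^2\ls R^2-h^2$ by \eqref{eq:gradient}. Integration by parts gives
\begin{equation}
\int_{S^2}\frac{\rho_K}{R+h}\,d\sigma
=\int_{S^2}\left(\frac{h}{R+h}+\frac{\|\nabla_Sh\|_2^2}{2(R+h)^2}\right)d\sigma
\ls\int_{S^2}\frac{2h+R-h}{2(R+h)}\,d\sigma=\frac12.
\end{equation}
Since $\rho_K\gr0$, the Cauchy--Schwarz inequality and \eqref{eq:rho} show that
\begin{equation}
w(K)^2\ls\int_{S^2}\frac{\rho_K}{R+h}\,d\sigma\int_{S^2}(R+h)\rho_K\,d\sigma\ls\frac12\big(Rw(K)+s(K)\big).
\end{equation}
This is \eqref{eq:bonnesen}. \hfill$\Box$

\medskip

\noindent{\it Note.} There is equality in \eqref{eq:bonnesen} for the ball of radius $R$ and, in the limit, for its diameter. Lower bounds for the mean width in terms of the circumradius, going back to Linhart, are discussed in \cite{BH-reverse}.

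\medskip

The next proposition confines any possible counterexample to a narrow range of volumes.

\begin{proposition}\label{prop:window}
Let $K$ be in normalized L\"owner position, and assume that $w(K)^3\gr\gamma\,v(K)$. Then $|K|\ls1.024\,|\Delta|$ in the general case, and $|K|\ls1.0091\,|O|$ in the symmetric case.
\end{proposition}

\begin{proof}
Set $w_1=2.252$ in the general case and $w_1=1.444$ in the symmetric case. The function $\psi(t)=t^2/(2t-R)$ is decreasing on $(R/2,R]$, and $\psi(w_1)$ equals $3.3720\ldots$ and $1.8038\ldots$ respectively. In both cases $\psi(w_1)<\gamma$.

We have $w(K)\ls R$. If $w(K)\gr w_1$, then \eqref{eq:vs}, \eqref{eq:john-ball} and Theorem \ref{th:bonnesen} would give
\begin{equation*}
\frac{w(K)^3}{v(K)}\ls\frac{w(K)^3}{s(K)}\ls\psi(w(K))\ls\psi(w_1)<\gamma.
\end{equation*}
Hence $w(K)<w_1$, and $v(K)\ls w(K)^3/\gamma<(w_1/w(P))^3v(P)$. Finally, $(2.252/2.23457)^3<1.024$ and $(1.444/1.43966)^3<1.0091$.
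\end{proof}

\section{Inscribed polytopes of maximal volume}

In the general case, let $T$ be a tetrahedron of maximal volume contained in $K$. In the symmetric case, let $T$ have maximal volume among the octahedra $\conv\{\pm p_1,\pm p_2,\pm p_3\}\subseteq K$. We define $\delta=\delta(K)\gr0$ by
\begin{equation}
|K|=(1+\delta)|T|.
\end{equation}
This parameter is invariant under invertible affine maps (linear maps, in the symmetric case), and it vanishes only if $K=T$. Our aim is to show that $\delta$ is small for the bodies of Proposition \ref{prop:window}. In each case we first prove that $|P|/|T|\ls1+O(\delta^2)$ in L\"owner's position. A rough bound for $\delta$ then improves itself.

We start with the general case.

\begin{lemma}\label{lem:tetra}
In the general case, assume that $\delta<1$.
\begin{enumerate}
\item[{\rm (i)}] If $K$ is in normalized L\"owner position, then $|\Delta|\ls e^{3\delta^2/2}\,|T|$.
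\item[{\rm (ii)}] If $T=\Delta$, then $\|x\|_2^2\ls9+24\delta^2$ for all $x\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1,\ldots,x_4$ be the barycentric coordinates of a point $x$ with respect to $T$. Replacing the $i$-th vertex of $T$ by $x$ multiplies the volume by $|x_i|$, so $x_i\ls1$ on $K$. Set $\e_i=\max_K(-x_i)\gr0$ and $\e=\sum_i\e_i$. From \eqref{eq:mixed} we have $V(K,T,T)=(1+\e)|T|$, and therefore
\begin{equation}
\e\ls\delta<1.
\end{equation}

(i) Set $y_i=(x_i+\e_i)/(1+\e_i)$ and $\theta_i=\e-\e_i$. For $x\in K$, the vector $y$ belongs to the polytope
\begin{equation*}
\Big\{y\in[0,1]^4:\sum_i(1+\e_i)y_i=1+\e\Big\}.
\end{equation*}
We claim that on this polytope
\begin{equation}\label{eq:quadric}
\sum_{i=1}^4\frac{y_i^2}{1+\theta_i^2}\ls1.
\end{equation}
By convexity it is enough to check the vertices. A vertex has at most one coordinate in $(0,1)$. Since $\e_i\ls\e<1$, it has exactly one coordinate equal to $1$. So, for some $i\neq j$, we have $y_i=1$ and $y_j=\theta_i/(1+\e_j)$, and the other coordinates vanish. At this point \eqref{eq:quadric} follows from
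\begin{equation*}
1+\theta_i^2\ls1+(\e_j+\theta_j)^2\ls(1+\e_j)^2+\theta_j^2\ls(1+\e_j)^2(1+\theta_j^2).
\end{equation*}

Let $\mu$ be as in \eqref{eq:john}, and let $G$ be the $4\times4$ matrix with entries $\int y_iy_j\,d\mu$. Hadamard's inequality, the arithmetic-geometric means inequality and \eqref{eq:quadric} give
\begin{equation}\label{eq:hadamard}
\det G\ls\prod_i\int y_i^2\,d\mu\ls4^{-4}\prod_i(1+\theta_i^2).
\end{equation}
The $y_i$ are affine functions of $x$, so $G$ does not change if $\mu$ is replaced by the uniform measure on the vertices of $\Delta$. Moreover, the functions $(x_i+\e_i)/(1+\e)$ are the barycentric coordinates with respect to a translate of $(1+\e)T$. It follows that
\begin{equation*}
\det G=4^{-4}\left(\frac{(1+\e)^4}{\prod_i(1+\e_i)}\cdot\frac{|\Delta|}{(1+\e)^3|T|}\right)^2.
\end{equation*}
Comparing with \eqref{eq:hadamard} we get
\begin{equation*}
\frac{|\Delta|}{|T|}\ls\frac{\prod_i(1+\e_i)}{1+\e}\prod_i(1+\theta_i^2)^{\frac12}
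\ls\exp\Big(\sum_{i<j}\e_i\e_j+\frac12\sum_i\theta_i^2\Big)=e^{3\e^2/2}.
\end{equation*}
Here we applied $(1+a)(1+b)\ls(1+a+b)e^{ab}$, $a,b\gr0$, three times, and then used $\sum_i\theta_i^2=2\e^2+\sum_i\e_i^2$.

(ii) The vertices of $\Delta$ have norm $3$ and mutual inner products $-3$, so $\|x\|_2^2=12\sum_ix_i^2-3$. If the negative coordinates of $x\in K$ have sum $-\nu$, then $\nu\ls\e$ and their squares add up to at most $\nu^2$. The other coordinates lie in $[0,1]$ and have sum $1+\nu$, so their squares add up to at most $1+\nu^2$. Thus $\sum_ix_i^2\ls1+2\delta^2$.
\end{proof}

\begin{proposition}\label{prop:tetra}
In the general case, if $K$ is in normalized L\"owner position and $|K|\ls1.024\,|\Delta|$, then $\delta<0.03$.
\end{proposition}

\begin{proof}
Let $X_1,\ldots,X_4$ be independent with distribution $\mu$, and let $Y$ be the volume of their convex hull. Since $Y^2$ is a polynomial of degree at most two in each $X_i$, its expectation depends only on the moments \eqref{eq:john}. We may therefore compute it with the uniform measure on the vertices of $\Delta$:
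\begin{equation*}
{\mathbb E}\,Y^2=\frac{4!}{4^4}|\Delta|^2=\frac{3}{32}|\Delta|^2.
\end{equation*}
On the other hand $Y\ls|T|$, and \eqref{eq:WW} gives ${\mathbb E}\,Y^2\ls|T|\,|K|/8$. Hence
\begin{equation*}
1+\delta\ls\frac43\left(\frac{|K|}{|\Delta|}\right)^2<1.4.
\end{equation*}
Now Lemma \ref{lem:tetra}\,(i) shows that
\begin{equation*}
1.024\,e^{3\delta^2/2}-1-\delta\gr0.
\end{equation*}
The left-hand side is a convex function of $\delta$. It is negative at $0.03$ and at $0.4$, where its first term is less than $1.026$ and $1.302$ respectively. So it is negative on $[0.03,0.4]$, and $\delta<0.03$.
\end{proof}

We pass to the symmetric case.

\begin{lemma}\label{lem:octa}
In the symmetric case, assume that $\delta\ls1/4$.
\begin{enumerate}
\item[{\rm (i)}] If $K$ is in normalized L\"owner position, then $|O|\ls(1+3\delta^2+4\delta^3)^{3/2}\,|T|$.
\item[{\rm (ii)}] If $T=O$ and $\delta\ls1/10$, then $\|x\|_2^2\ls3+24\delta^2$ for all $x\in K$.
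\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=\conv\{\pm p_1,\pm p_2,\pm p_3\}$ and $x=x_1p_1+x_2p_2+x_3p_3$. The maximality of $T$ gives $|x_a|\ls1$ on $K$. Consider the linear forms
\begin{equation*}
z_1=x_1+x_2+x_3,\quad z_2=x_1-x_2-x_3,\quad z_3=-x_1+x_2-x_3,\quad z_4=-x_1-x_2+x_3.
\end{equation*}
Then $T=\{\max_i|z_i|\ls1\}$, $\sum_iz_i=0$ and $\sum_iz_i^2=4\sum_ax_a^2$. Also, $|z_i+z_j|\ls2$ on $K$ whenever $i\ne j$. Set $r_i=1+\e_i=\max_K|z_i|$ and $\e=\sum_i\e_i$. From \eqref{eq:mixed} we have $V(K,T,T)=(1+\e/4)|T|$, so $\e\ls4\delta\ls1$.

Fix $x\in K$. Since the $z_i$ add up to zero, one of the following two cases occurs.

\smallskip

(a) {\it The $z_i$ split into a non-negative pair and a non-positive pair.} Let $\{i,j\}$ be one of the pairs, and set $t=\e_i+\e_j$. We have $|z_i|\ls r_i$, $|z_j|\ls r_j$ and $|z_i|+|z_j|\ls2$. Under these constraints, a convex function of $(|z_i|,|z_j|)$ which is increasing in each variable is maximal at $(r_i,2-r_i)$ or at $(2-r_j,r_j)$. Since $r_i+(2-r_i)^2/r_j=2-t+t^2/r_j$, this gives
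\begin{equation*}
\frac{z_i^2}{r_i}+\frac{z_j^2}{r_j}\ls2-t+t^2\qquad\hbox{and}\qquad z_i^2+z_j^2\ls2+2t^2.
\end{equation*}
Adding over the two pairs we obtain
\begin{equation}\label{eq:two-bounds}
\sum_i\frac{z_i^2}{r_i}\ls4-\e+\e^2\qquad\hbox{and}\qquad\sum_iz_i^2\ls4+2\e^2.
\end{equation}

(b) {\it Three of the $z_i$ have the same strict sign.} The modulus of the fourth, which is at most $1+\e$, is then the sum of their moduli. Hence $\sum_iz_i^2/r_i\ls\sum_i|z_i|\ls2+2\e\ls4-\e+\e^2$. If $\delta\ls1/10$, we also have $\sum_iz_i^2\ls2(1+\e)^2<4$.

\smallskip

Thus the first bound in \eqref{eq:two-bounds} always holds on $K$, and the second holds if $\delta\ls1/10$. When $T=O$ we have $\|x\|_2^2=\frac34\sum_iz_i^2$, and (ii) follows.

For (i), set $\eta=\e/4\ls\delta$ and $Q(x)=\frac14\sum_iz_i^2/r_i$. Any three of the forms $z_i$ have determinant $\pm4$ in the coordinates $x_a$. By the Cauchy--Binet formula,
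\begin{equation*}
\det Q=\frac{r_1+r_2+r_3+r_4}{4\,r_1r_2r_3r_4}\gr(1+\eta)^{-3}.
\end{equation*}
The ellipsoid $\{\sum_ax_a^2\ls1\}$ has volume $\pi|T|$. So the ellipsoid $\{Q\ls1-\eta+4\eta^2\}$, which contains $K$, has volume at most
\begin{equation*}
\pi|T|\,\big((1-\eta+4\eta^2)(1+\eta)\big)^{\frac32}=\pi|T|\,(1+3\eta^2+4\eta^3)^{\frac32}.
\end{equation*}
The L\"owner ellipsoid of $K$ has volume $\pi|O|$, and (i) follows.
\end{proof}

This time the rough bound for $\delta$ will come from a single facet of the convex hull of the contact points. We need an elementary inequality for spherical triangles.

\begin{lemma}\label{lem:triangle}
Let $u_1,u_2,u_3\in S^2$ be affinely independent, and assume that their affine hull is at distance at least $1/\sqrt3$ from the origin. Set $D=|\det(u_1,u_2,u_3)|$ and $p=\sum_{i<j}\langle u_i,u_j\rangle$. Then $p\gr0$ and
\begin{equation}\label{eq:triangle}
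1-D^2\ls\frac{22}{9}p+\frac53p^2.
\end{equation}
\end{lemma}

\begin{proof}
The centroid of the $u_i$ has squared norm $(3+2p)/9\gr1/3$, so $p\gr0$. Denote the three inner products by $a,b,c$, and set $q=a^2+b^2+c^2$ and $m=abc$. The Gram matrix $G$ of the $u_i$ has determinant $D^2=1-q+2m>0$. The inverse square of the distance from the origin to the affine hull is the sum of the entries of $G^{-1}$, which is $(3-2q-2p+p^2)/D^2$. Our assumption therefore reads
\begin{equation}\label{eq:gram}
q-6m\ls2p-p^2.
\end{equation}
This gives $1-D^2\ls2p-p^2+4m$, and it remains to check that $4m\ls\frac49p+\frac83p^2$.

This is clear if $m\ls0$. If $a,b,c>0$, then $4m\ls4p^3/27\ls4p^2/9$, because $p\ls3$. Otherwise we may assume that $b,c<0<a<1$. Set $t=-b-c$, so that $a=p+t$ and $bc\ls t^2/4$. Then
\begin{equation*}
q-6m=a^2+t^2-(2+6a)bc\gr a^2-t^2+\frac32t^2(1-a)=2ap-p^2+\frac32t^2(1-a).
\end{equation*}
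Comparing with \eqref{eq:gram} and dividing by $1-a$, we get $t^2\ls4p/3\ls(p+\frac13)^2$. Therefore $4m\ls at^2\ls\frac43p\,(2p+\frac13)$, as required.
\end{proof}

\begin{proposition}\label{prop:octa}
In the symmetric case, if $K$ is in normalized L\"owner position and $|K|\ls1.0091\,|O|$, then $\delta<0.01$.
\end{proposition}

\begin{proof}
The polytope $L=\frac1{\sqrt3}\conv({\rm supp}\,\mu)$ has its vertices on $S^2$, contains $\frac1{\sqrt3}B_2^3$ by \eqref{eq:john-ball}, and has volume at most $1.0091\cdot\frac43$. Triangulate its facets without adding vertices. Lemma \ref{lem:triangle} applies to each triangle. Let $D$ and $p$ be as in that lemma, and let $\Omega$ be the solid angle that the triangle subtends at the origin. Summing over the triangles, we have $\sum\Omega=4\pi$ and $\sum D=6|L|\ls8\cdot1.0091$. So some triangle satisfies
\begin{equation*}
\frac{\Omega}{2}\gr\frac{\pi}{4\cdot1.0091}\,D\gr0.778\,D.
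\end{equation*}
By the Euler--Lagrange formula for a solid angle (see \cite{Eriksson}), $\tan(\Omega/2)=D/(1+p)$. Since $t\cot t\ls1-t^2/3$ on $(0,\pi)$, we obtain
\begin{equation*}
p\ls D\cot(0.778\,D)-1\ls\frac1{0.778}-1-\frac{0.778}{3}D^2\ls0.0261+0.26\,(1-D^2).
\end{equation*}
In particular $p<0.3$. Inserting \eqref{eq:triangle} we get
\begin{equation*}
0.434\,p^2-0.364\,p+0.0261\gr0.
\end{equation*}
This quadratic is negative at $0.08$ and at $0.3$, so $p<0.08$. Then \eqref{eq:triangle} gives $1-D^2<0.207$, and hence $D>0.89$.

If $u_1,u_2,u_3$ are the vertices of this triangle, the octahedron $\conv\{\pm\sqrt3u_i\}$ lies in $K$ and has volume $D|O|$. Therefore $1+\delta\ls1.0091/0.89<1.14$. Now Lemma \ref{lem:octa}\,(i) shows that
\begin{equation*}
1.0091\,(1+3\delta^2+4\delta^3)^{\frac32}-1-\delta\gr0.
\end{equation*}
The left-hand side is convex for $\delta\gr0$. It is negative at $0.01$ and at $0.14$, where its first term is less than $1.0096$ and $1.117$ respectively. It follows that $\delta<0.01$.
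\end{proof}

\section{Mean width near the tetrahedron and the octahedron}

We now leave L\"owner's position and make $T$ regular. By Lemmas \ref{lem:tetra}\,(ii) and \ref{lem:octa}\,(ii), the body then extends beyond the circumscribed ball of $T$ by an amount of order $\delta^2$ only. This allows us to linearize \eqref{eq:surface}.

\begin{proposition}\label{prop:local}
Assume that $T=P$, and that $\delta\ls0.03$ in the general case or $\delta\ls0.01$ in the symmetric case. Then
\begin{equation}\label{eq:local}
w(K)\ls(1+0.328\,\delta)\,w(P).
\end{equation}
In particular, $w(K)^3<\gamma\,v(K)$ unless $K=P$.
\end{proposition}

\begin{proof}
Write $h_K=h_P+g$, where $g\gr0$. We have $\|x_P(u)\|_2=R$ almost everywhere, while $\|x_K(u)\|_2^2\ls R^2+24\delta^2$. Since $B_2^3\subseteq K$ and $s(P)=v(P)$, from \eqref{eq:vs} and \eqref{eq:surface} we get
\begin{equation}\label{eq:local-1}
\delta\,v(P)=v(K)-v(P)\gr s(K)-s(P)\gr3\int_{S^2}h_P\,g\,d\sigma-12\delta^2.
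\end{equation}

We need a second bound for $g$ in the directions where $h_P$ is small. Let $\widetilde K$ be the Minkowski average of the images of $K$ under the symmetry group of $P$. This group is transitive on the facets of $P$. So, by \eqref{eq:mixed}, the value of $h_{\widetilde K}$ at every facet normal of $P$ is $V(K,P,P)/|P|\ls1+\delta$. This means that $\widetilde K\subseteq(1+\delta)P$. For any $\tau>0$ the function $(\tau-h_P)_+$ is non-negative and invariant under the group, and hence
\begin{equation}\label{eq:local-2}
\int_{S^2}(\tau-h_P)_+\,g\,d\sigma=\int_{S^2}(\tau-h_P)_+(h_{\widetilde K}-h_P)\,d\sigma\ls\delta\int_{S^2}(\tau-h_P)_+h_P\,d\sigma.
\end{equation}

We choose $\tau=2$ if $P=\Delta$, and $\tau=4/3$ if $P=O$. The midpoint of two distinct vertices has norm at most $\sqrt3$ and $\sqrt{3/2}$ respectively, which is less than $\tau$. So the caps $\{u\in S^2:\langle y,u\rangle>\tau\}$, where $y$ runs over the vertices of $P$, are disjoint, and $h_P(u)=\langle y,u\rangle$ on the cap of $y$. Under $\sigma$, the function $\langle y,\cdot\rangle$ is uniformly distributed on $[-R,R]$. Therefore
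\begin{equation*}
\int_{S^2}(h_P-\tau)_+h_P\,d\sigma=\frac{N}{2R}\int_\tau^R(t-\tau)t\,dt=\frac{N(R-\tau)^2(2R+\tau)}{12R}.
\end{equation*}
Also, \eqref{eq:surface} gives $\int h_P^2\,d\sigma=(2v(P)+R^2)/3$. Writing $(\tau-h_P)_+=\tau-h_P+(h_P-\tau)_+$, we can now evaluate the last integral in \eqref{eq:local-2}.

Since $\tau\ls h_P+(\tau-h_P)_+$ and $g\gr0$, the bounds \eqref{eq:local-1} and \eqref{eq:local-2} combine to
\begin{equation*}
\tau\big(w(K)-w(P)\big)=\tau\int_{S^2}g\,d\sigma\ls\delta\,(\alpha+4\delta),
\end{equation*}
where
\begin{equation*}
\alpha=\tau\,w(P)-\frac{v(P)+R^2}{3}+\frac{N(R-\tau)^2(2R+\tau)}{12R}.
\end{equation*}
If $P=\Delta$, then $\alpha<1.256$, $4\delta\ls0.12$ and $\tau w(P)>4.469$. If $P=O$, then $\alpha<0.589$, $4\delta\ls0.04$ and $\tau w(P)>1.919$. In both cases $\alpha+4\delta\ls0.328\,\tau w(P)$, which proves \eqref{eq:local}.

Finally, $(1+0.328\,\delta)^3<1+\delta$ for $0<\delta\ls0.03$, and the last assertion follows.
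\end{proof}

\noindent{\bf Proof of Theorems \ref{th:general} and \ref{th:symmetric}.} If $K$ is an affine image of $P$, then equality holds by \eqref{eq:wP}. Assume that it is not, so that $\delta(K)>0$. We must find an affine image of $K$ for which $w^3<\gamma\,v$.

Put $K$ in normalized L\"owner position. If $w(K)^3<\gamma\,v(K)$, we are done. Otherwise Proposition \ref{prop:window} applies. Proposition \ref{prop:tetra} then gives $\delta<0.03$ in the general case, and Proposition \ref{prop:octa} gives $\delta<0.01$ in the symmetric case. Let $K'$ be the image of $K$ under an affine map, linear in the symmetric case, that sends $T$ onto $P$. Then $P$ is an inscribed tetrahedron or octahedron of maximal volume in $K'$, and $\delta(K')=\delta>0$. By Proposition \ref{prop:local}, $w(K')^3<\gamma\,v(K')$. \hfill$\Box$

\begin{question}
Let $n\gr4$ and $1\ls k\ls n-2$. Does the simplex maximize $\min_{A\in SL(n)}V_k(A(K))$ among all convex bodies of volume $1$ in $\R^n$? The case $k=n-2$ would give the sharp bound for \eqref{eq:average} in every dimension.
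\end{question}

\begin{question}
In the symmetric class in $\R^3$, the extremal body is the octahedron for $k=1$ and the cube for $k=2$. Which symmetric bodies are extremal for $1\ls k\ls n-2$ when $n\gr4$?
\end{question}

\end{document}
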